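\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\aA}{{\cal A}}
\newcommand{\DD}{{\cal D}}
\newcommand{\EE}{{\cal E}}
\newcommand{\GG}{{\cal G}}
\newcommand{\II}{{\cal I}}
\newcommand{\KK}{{\cal K}}
\newcommand{\MM}{{\cal M}}
\newcommand{\PP}{{\cal P}}
\newcommand{\RR}{{\cal R}}
\newcommand{\XX}{{\cal X}}
\newcommand{\ZZ}{{\cal Z}}
\newcommand{\diver}{\mathop{\rm div}\nolimits}
\newcommand{\curl}{\mathop{\rm curl}\nolimits}
\newcommand{\Real}{\mathop{\rm Re}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
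\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{The Bardos--Tartar conjecture for two-dimensional Navier--Stokes equations in a channel with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the range of the 2D Navier--Stokes semigroup in a periodic channel with no-slip walls. The external force is an arbitrary stationary shear force, for instance zero or a constant pressure drop. We prove that the range is dense in the energy space at every positive time. This settles the Bardos--Tartar conjecture for the channel; the conjecture was recently proved for periodic boundary conditions. More precisely, any state can be approximated by the value of a solution defined for all real times, and any finite-dimensional projection of that value can be prescribed exactly. The proof carries the method of convexification and uniform approximate controllability over to a system with no control force, whose role is taken by the instability of a rapidly oscillating shear flow.
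\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\label{s0}
We consider the Navier--Stokes (NS) system
\begin{equation}\label{1}
\p_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=h(y)\ee,\qquad \diver u=0,
\end{equation}
in the channel $D=(\R/\ell\Z)\times(0,2\pi)$ with coordinates $(x,y)$. Here $\ell>0$, $\ee=(1,0)$, and $h\in L^2(0,2\pi)$ is a given function. The fluid adheres to the walls:
\begin{equation}\label{2}
u=0\quad\mbox{for $y=0$ and $y=2\pi$}.
\end{equation}
The choice $h=0$ gives the unforced system, and $h={\rm const}$ gives the plane Poiseuille problem. Since $\ell$ and $h$ are arbitrary, scaling reduces any width and any viscosity to the width $2\pi$ and $\nu=1$, which we assume from now on.

Problem \eqref{1}, \eqref{2} generates a semigroup $S_t$ in the space $H$ of square-integrable divergence-free fields tangent to the walls. The operators $S_t$ are smoothing, so they are not surjective for $t>0$. In their work on backward uniqueness, Bardos and Tartar~\cite{BT} conjectured that for the 2D NS system
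\begin{equation}\label{3}
S_t(H)\mbox{ is dense in $H$ for every $t>0$}.
\end{equation}
In other words, the system should be approximately controllable when the only control is the initial state. We prove \eqref{3} for problem \eqref{1}, \eqref{2}. We also show that the smaller set $\bigcap_{t>0}S_t(H)$ is dense, and that every finite-dimensional projection maps it onto the whole range of that projection.

Earlier results concern periodic boundary conditions. Constantin, Foias, Kukavica, and Majda~\cite{CFKM} proved that the values of solutions which exist for all negative times and grow at most exponentially project onto every space of low Fourier modes. This gives density in a norm weaker than that of $H$. Vukadinovic~\cite{Vuk} obtained density in the energy norm for a class of filtered equations, and Guo and Titi~\cite{GT} discussed the question for other dissipative models. The periodic case of \eqref{3} was recently proved by Barnes, Liew, and Titi~\cite{BLT}. The approach of~\cite{CFKM} depends on the fact that the nonlinearity conserves enstrophy. A no-slip wall creates vorticity and destroys this property, and to our knowledge \eqref{3} has not been established in any domain with such a wall.

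\smallskip
Our strategy comes from control theory. Agrachev and Sarychev~\cite{AS} showed that averaging the quadratic term over rapid oscillations produces new directions in which the NS system can be moved. Shirikyan~\cite{Shi} carried out this convexification continuously with respect to the target. He thus obtained {\it uniform approximate controllability\/}, and deduced from it exact controllability in projections by the Brouwer theorem. We follow the same plan. However, no force is available to create the oscillations, and they have to emerge from the flow itself after an arbitrarily long time. This is arranged as follows.
\begin{itemize}
\item[\bf(i)] The shear flow $Ne^{-N^2t}\sin(Ny)\ee$ satisfies \eqref{2}. It is very large and unstable for $t<0$, and it disappears shortly after $t=0$. In the absence of walls, a one-parameter family of solutions with spatial period of order $1/N$ branches off from it at $t=-\infty$.
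\item[\bf(ii)] We let the parameter be a function $A(x,y)$ and show that the resulting field is close to an exact solution of \eqref{1}, \eqref{2}. When the oscillations have died out, their Reynolds stress leaves behind the divergence-free part of $\p_x\rho(A)\ee$. Here $\rho$ is an unbounded function independent of $N$.
\item[\bf(iii)] Rapid switching between several functions $A$ in the variable $y$ produces convex combinations of such fields. Together with shear flows, these combinations are dense in $H$.
\end{itemize}
The main difficulty lies in (ii). We must invert the linearised no-slip problem on an infinite time interval, on which the Reynolds number is unbounded, with estimates independent of $N$. The unstable eigenvalues fill an interval as $N\to\infty$, so that there is no uniform spectral gap. We use a weight whose exponential rate moves slowly through the spectrum. The resulting loss is smaller on the walls than in the interior, and it is compensated by the thinness of the boundary layer.

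Several other ingredients have well-known origins. The instability of the sinusoidal flow goes back to Meshalkin and Sinai~\cite{MS}. We study it with Arnold's quadratic form~\cite{Arn}, using the index argument for Hamiltonian systems (see~\cite{LZ}) and the invariant cone of~\cite{CFKM}. The transfer from decaying high frequencies to low ones is the mechanism used by Bourgain and Pavlovi\'c~\cite{BP} and by Coiculescu and Palasek~\cite{CP}. Improving an approximate solution until a crude energy estimate applies is Grenier's method~\cite{Gre}, and logarithmically convex weights are classical in backward uniqueness~\cite{AN}.

The construction requires exact shear solutions. It therefore says nothing about general bounded domains or about forces depending on $x$.

\smallskip
Section~\ref{s1} contains some facts on the NS semigroup and the Rayleigh equation. The main theorems are stated in Section~\ref{s2} and proved in Section~\ref{s3}. The Appendix establishes the estimate for the inviscid linear problem that is needed in step (ii).

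\medskip
{\bf Notation}. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product in $L^2$. We set $\nabla^\bot\psi=(-\p_y\psi,\p_x\psi)$ and $\curl w=\p_xw_2-\p_yw_1$, so that $\curl\nabla^\bot\psi=\Delta\psi$, and
$$
Q(v,w)=(v\cdot\nabla)w+(w\cdot\nabla)v .
$$
In any channel, $\Pi$ is the orthogonal projection in $L^2$ onto the divergence-free fields tangent to the walls, and $L=-\Pi\Delta$ is the Stokes operator with the no-slip condition. The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on $N$, unless we write $C_N$. In Section~\ref{s3}, the variables $s$ and $t$ are always related by
$$
s=e^{-t}.
$$

\section{Preliminaries}
\label{s1}

\subsection{Eternal solutions and attainable mappings}
\label{s1.1}
We use the classical theory of the 2D NS system (see~\cite{Tem}). For any $u_0\in H$, problem \eqref{1}, \eqref{2} has a unique weak solution $S_tu_0$, and the mapping $(t,u_0)\mapsto S_tu_0$ is continuous from $[0,\infty)\times H$ to $H$. For $t>0$, the operator $S_t$ takes bounded subsets of $H$ to bounded subsets of $H^1$. Together with the Aubin--Lions lemma and uniqueness, this gives
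\begin{equation}\label{1.1}
u_n\rightharpoonup u_0\ \mbox{ in $H$}\quad\Longrightarrow\quad S_tu_n\to S_tu_0\ \mbox{ in $H$ for $t>0$}.
\end{equation}

Let $Z_h\in C^1[0,2\pi]$ be the solution of $-Z_h''=h$ vanishing at $0$ and $2\pi$. Denote by $\ZZ$ the affine space of functions
\begin{equation}\label{1.2}
Z(t,y)=Z_h(y)+\sum_{j=1}^nz_je^{-j^2t/4}\sin(jy/2),\qquad n\ge1,\quad z_j\in\R .
\end{equation}
For $Z\in\ZZ$, the shear flow $Z\ee$ solves \eqref{1}, \eqref{2} for all $t\in\R$.

A function $u\in C(\R,H)$ is called an {\it eternal solution\/} if $u(t+\tau)=S_\tau u(t)$ for all $t\in\R$ and $\tau\ge0$. Let $\EE$ be the set of eternal solutions such that
$$
\|u(t)-Z(t)\ee\|\to0\quad\mbox{as $t\to-\infty$, for some $Z\in\ZZ$}.
$$
This set is invariant under translations in time, and its elements grow at most exponentially as $t\to-\infty$.

\begin{definition}\label{d1.1}
Let $\KK$ be a compact metric space. A family $\{u_\xi,\xi\in\KK\}\subset\EE$ is said to be {\it continuous\/} if $\xi\mapsto u_\xi(t)$ is continuous from $\KK$ to $H$ for every $t\in\R$. A continuous mapping $f:\KK\to H$ is said to be {\it attainable\/} if for any $\e>0$ there is a continuous family $\{u_\xi\}\subset\EE$ such that $\sup_\xi\|u_\xi(0)-f(\xi)\|<\e$.
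\end{definition}

A uniform limit of attainable mappings is obviously attainable. The same is true for weak limits.

\begin{lemma}\label{l1.2}
Let $f_n:\KK\to H$ be attainable and uniformly bounded, and let $f:\KK\to H$ be continuous. Suppose that $(f_n(\xi),\varphi)\to(f(\xi),\varphi)$ uniformly in $\xi$ for every $\varphi$ in a dense subset of $H$. Then $f$ is attainable.
\end{lemma}

\begin{proof}
Let $\delta>0$. The mappings $S_\delta\circ f_n$ are attainable, because $S_\delta$ is continuous and $\EE$ is translation invariant. If $\xi_n\to\xi$, then $f_n(\xi_n)\rightharpoonup f(\xi)$. By \eqref{1.1} and the compactness of $\KK$, it follows that $S_\delta\circ f_n\to S_\delta\circ f$ uniformly. Thus $S_\delta\circ f$ is attainable, and it converges to $f$ uniformly as $\delta\to0$.
\end{proof}

\subsection{The Rayleigh equation for a sinusoidal flow}
\label{s1.2}
Let us linearise the Euler equation at $\sin y\,\ee$ and consider stream functions $\psi(y)e^{i\kappa x}$ with $\kappa>0$. The generator acts on the vorticity by the formula
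\begin{equation}\label{1.3}
M\omega=-i\kappa\sin y\,(\omega+\psi),\qquad\omega=\psi''-\kappa^2\psi .
\end{equation}
For $\Real z>0$, the relation $M\omega=z\omega$ is equivalent to the Hill equation
\begin{equation}\label{1.4}
\psi''=q\psi,\qquad q(y,z)=\kappa^2-1+\frac{z}{z+i\kappa\sin y}.
\end{equation}
Let $\phi_1$ and $\phi_2$ be its solutions with Cauchy data $(1,0)$ and $(0,1)$ at $y=0$, and let
$$
\DD(z)=\DD(z;\kappa)=\tfrac12\bigl(\phi_1(2\pi)+\phi_2'(2\pi)\bigr).
$$
These functions are holomorphic in $z$ and continuous in $(z,\kappa)$. As $z\to\infty$, we have $q\to\kappa^2$, and hence
\begin{equation}\label{1.5}
\DD(z)\to\cosh2\pi\kappa>1,\qquad\phi_2(2\pi)\to\kappa^{-1}\sinh2\pi\kappa .
\end{equation}
Equation \eqref{1.4} has a non-zero solution satisfying $\psi(y+2\pi)=e^{i\theta}\psi(y)$ if and only if $\DD(z)=\cos\theta$.

\begin{lemma}\label{l1.3}
Let $\kappa^2>3/4$. Then the following assertions hold in the half-plane $\Real z>0$.
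\begin{itemize}
\item[\bf(i)] The function $\phi_2(2\pi)$ does not vanish.
\item[\bf(ii)] For $\theta\in[0,\pi]$, the equation $\DD(z)=\cos\theta$ has at most one root. This root is real and simple, and the corresponding solution with $\psi(y+2\pi)=e^{i\theta}\psi(y)$ is unique up to a factor. If $\theta=0$, then $\psi$ has a non-zero mean value.
\item[\bf(iii)] If $\kappa<1$, then $\DD(\sigma)=1$ for some $\sigma>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider \eqref{1.3} on $(0,2\pi)$, with either the Dirichlet or the $e^{i\theta}$-periodic condition for $\psi$. The operator $M$ is skew-symmetric for the Hermitian form
$$
G(\omega)=\int_0^{2\pi}(\omega+\psi)\bar\omega\,dy .
$$
Therefore $G$ vanishes on the span of all eigenfunctions whose eigenvalues have positive real part. In the trigonometric basis, $G$ is diagonal with coefficients $1-(\kappa^2+l^2)^{-1}$, where $l$ is the frequency. These coefficients are positive for $|l|\ge1/2$.

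In the Dirichlet case $l\in\{\frac12,1,\frac32,\dots\}$, so that $G$ is positive definite. This proves (i).

In the second case $l\in\theta/2\pi+\Z$, and $G$ is positive definite on the hyperplane where the coefficient with $l=\theta/2\pi$ vanishes. The above span meets this hyperplane only at zero, and so its dimension is at most one. This proves the two uniqueness claims in (ii) and the claim about the mean value. Since $q(y,\bar z)=\overline{q(y+\pi,z)}$, we have $\DD(\bar z)=\overline{\DD(z)}$, and the root is real. If it were multiple, then some values in $[-1,1]$ close to $\cos\theta$ would have two preimages, which is impossible.

Finally, if $z\to0$ along the positive axis, then $q\to\kappa^2-1$ boundedly and almost everywhere. Hence $\DD(z)\to\cos(2\pi\sqrt{1-\kappa^2})<1$. Since $\DD$ is real on that axis, (iii) follows from \eqref{1.5}.
\end{proof}

We now fix, for the rest of the paper, a number $k\in(\sqrt3/2,1)$ such that $k\ell/2\pi$ is rational, and we denote by $\sigma$ the root in (iii) for $\kappa=k$. The large parameter $N$ always runs over the positive integers for which $kN\ell\in2\pi\Z$.

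\section{Main results}
\label{s2}

\subsection{Density of the range and exact controllability in projections}
\label{s2.1}
Let $F\subset H$ be a finite-dimensional subspace and let ${\mathsf P}_F:H\to H$ be a continuous projection onto $F$, not necessarily orthogonal.

\begin{theorem}\label{t2.1}
Let $\ell>0$ and $h\in L^2(0,2\pi)$. For any $\hat u\in H$ and $\e>0$, problem \eqref{1}, \eqref{2} has an eternal solution $u\in\EE$ such that
$$
\|u(0)-\hat u\|<\e,\qquad{\mathsf P}_Fu(0)={\mathsf P}_F\hat u .
$$
\end{theorem}

Since $u(0)=S_tu(-t)$ for every $t>0$, we obtain the following consequence.

\begin{corollary}\label{c2.2}
The set $\bigcap_{t>0}S_t(H)$ is dense in $H$, and its image under ${\mathsf P}_F$ is equal to $F$. In particular, the Bardos--Tartar conjecture \eqref{3} is true for problem \eqref{1}, \eqref{2}.
\end{corollary}

\subsection{Uniform approximate controllability by the initial state}
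\label{s2.2}
We deduce Theorem~\ref{t2.1} from the following counterpart of uniform approximate controllability.

\begin{theorem}\label{t2.3}
For any compact set $\KK\subset H$ and any $\e>0$, there is a continuous family $\{u_\xi,\xi\in\KK\}\subset\EE$ such that
$$
\|u_\xi(0)-\xi\|<\e\quad\mbox{for all $\xi\in\KK$}.
$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t2.1}]
We use the argument of~\cite{Shi}. Let $B$ be the closed ball in $F$ of radius $\e/2$ centred at zero. Apply Theorem~\ref{t2.3} to $\KK=\hat u+B$ with accuracy $\e/(2+2\|{\mathsf P}_F\|)$. The continuous mapping
$$
f\mapsto{\mathsf P}_F\bigl(\hat u+f-u_{\hat u+f}(0)\bigr)
$$
takes $B$ into itself. By the Brouwer theorem, it has a fixed point $f$, and the solution $u=u_{\hat u+f}$ has both required properties.
\end{proof}

\section{Proof of Theorem~\ref{t2.3}}
\label{s3}

\subsection{Scheme of the proof}
\label{s3.1}
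The proof consists of four propositions. The first concerns flows without walls. Let $\T=(\R/\frac{2\pi}k\Z)\times(\R/2\pi\Z)$, let $\langle\cdot\rangle$ be the mean value over $\T$, and let
$$
U(t,y)=s\sin y\,\ee .
$$
Consider a function $f(t,x,y,a)$ on $\R\times\T\times\R$ that is continuous together with all its derivatives in $(x,y,a)$. We say that $f$ has {\it order\/} $\mu$ if $f$ and each of these derivatives are $O(e^{-\mu's})$ for $t\le0$ and every $\mu'<\mu$, uniformly for bounded $a$. Multiplication by a power of $s$ does not change the order. We call $f$ a {\it profile\/} if the following three conditions hold:
\begin{itemize}
\item $f$ has order $\sigma$;
\item for any $\mu$, the restriction of $f$ to $t\le0$ is the sum of a function of order $\mu$ and a polynomial in $a$ and $e^{\pm ikx}$ with coefficients depending on $(t,y)$;
\item $f$ and its derivatives in $(x,y,a)$ decay exponentially as $t\to+\infty$, uniformly for bounded $a$.
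\end{itemize}

\begin{proposition}\label{p3.1}
{\bf(unstable solutions)}
There are smooth real functions $\varPsi$ and $P$ on $\R\times\T\times\R$, vanishing for $a=0$, with the following properties.
\begin{itemize}
\item[\bf(i)] The functions $\varPsi$, $\p_t\varPsi$, and $P$ are profiles. If $W=\nabla^\bot\varPsi$, then for each $a$ the pair $(U+W,P)$ solves the unforced NS system on $\R\times\T$.
\item[\bf(ii)] The matrix
$$
R(a)=\int_\R\bigl\langle(U+W)\otimes(U+W)-U\otimes U\bigr\rangle\,dt
$$
is diagonal. The function $\rho=R_{22}-R_{11}$ is smooth, non-negative, and unbounded, and $\rho(0)=0$.
\end{itemize}
\end{proposition}

The second proposition concerns the enlarged channel $D_N=(\R/N\ell\Z)\times(0,2\pi N)$. For functions on $D_N$, we denote by $\langle\cdot\rangle_N$ the mean value and use the normalised norms
$$
|w|_0=\langle|w|^2\rangle_N^{1/2},\qquad|w|_1=|w|_0+|\nabla w|_0 .
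$$
We say that a function has {\it degree\/} $d$ if its Fourier series in $x$ contains only the frequencies
\begin{equation}\label{3.1}
\kappa=jk+\frac{2\pi m}{N\ell},\qquad j,m\in\Z,\quad|j|,|m|\le d .
\end{equation}
For such functions, the one-dimensional Sobolev inequality gives
\begin{equation}\label{3.2}
\|w\|_{L^\infty}\le C(d)N^{1/2}|w|_1 .
\end{equation}
Let $b=U+Y(t,y)\ee$, where $Y$ is a continuous function of $t\le0$ with values in $C^1[0,2\pi N]$ such that
\begin{equation}\label{3.3}
\sup_{t\le0}s^{-1/6}\|Y(t)\|_{C^1}\le1 .
\end{equation}
The NS operator linearised at $b$ is
$$
\PP w=\p_tw+Lw+\Pi Q(b,w).
$$

\begin{proposition}\label{p3.2}
{\bf(solvability of the linearised problem)}
Let $d\ge1$ and $0<\beta'<\beta$. There is $C>0$ such that the following holds for all sufficiently large $N$. To each $Y$ satisfying \eqref{3.3} and each continuous function $f:(-\infty,0]\to L^2(D_N,\R^2)$ of degree $d$ for which the right-hand side of \eqref{3.4} is finite, one can assign a strong no-slip solution $w$ of the equation $\PP w=\Pi f$ on $(-\infty,0]$ that has degree $d$ and satisfies
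\begin{equation}\label{3.4}
\sup_{t\le0}e^{\beta's}|w(t)|_1\le C\sup_{t\le0}e^{\beta s}|f(t)|_0 .
\end{equation}
The mapping $(Y,f)\mapsto w$ is continuous for the norms in \eqref{3.3} and \eqref{3.4}.
\end{proposition}

We emphasise that $\beta$ may be smaller than the growth rate $\sigma$.

We now return to the channel $D$. Let $\aA$ be the space of real functions
\begin{equation}\label{3.5}
A(x,y)=\sum_{|m|\le n}A_m(y)e^{2\pi imx/\ell},\qquad n\ge1,\quad A_m\in C_0^\infty(0,2\pi),
\end{equation}
and let
$$
\Theta(A)=\Pi\bigl(\p_x\rho(A)\,\ee\bigr)\in H .
$$
A family $\{(Z_\xi,A_\xi),\xi\in\KK\}\subset\ZZ\times\aA$ is said to be continuous if $n$ in \eqref{1.2} and \eqref{3.5} does not depend on $\xi$, and the coefficients $z_j\in\R$ and $A_m\in C^\infty[0,2\pi]$ depend continuously on $\xi$.

\begin{proposition}\label{p3.3}
{\bf(transfer principle)}
For any continuous family $\{(Z_\xi,A_\xi)\}$, the mapping $\xi\mapsto Z_\xi(0)\ee+\Theta(A_\xi)$ is attainable.
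\end{proposition}

\begin{proposition}\label{p3.4}
{\bf(convexification principle)}
\begin{itemize}
\item[\bf(i)] The convex hull of the set $\{Z(0)\ee+\Theta(A):Z\in\ZZ,\ A\in\aA\}$ is dense in $H$.
\item[\bf(ii)] Let $(Z^i,A^i)\in\ZZ\times\aA$, $i=1,\dots,m$, and let $\lambda_i:\KK\to[0,1]$ be continuous functions whose sum is $1$. Then the following mapping is attainable:
\begin{equation}\label{3.6}
\xi\mapsto\sum_{i=1}^m\lambda_i(\xi)\bigl(Z^i(0)\ee+\Theta(A^i)\bigr).
\end{equation}
\end{itemize}
\end{proposition}

Theorem~\ref{t2.3} follows from Proposition~\ref{p3.4}. Indeed, cover $\KK\subset H$ by finitely many balls of radius $\e/2$ centred at points of the convex hull in (i). A partition of unity gives a mapping of the form \eqref{3.6} that differs from the identity on $\KK$ by less than $\e/2$. By (ii), this mapping is attainable.

\subsection{Unstable solutions: proof of Proposition~\ref{p3.1}}
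\label{s3.2}
In this subsection, norms are taken with respect to the normalised measure on $\T$, and all vorticities and stream functions have zero mean value. The equation for $\omega=\Delta\varPsi$ is
\begin{equation}\label{3.7}
\p_t\omega=\Delta\omega+sM\omega-W\cdot\nabla\omega,\qquad M\omega=-\sin y\,\p_x(\omega+\varPsi).
\end{equation}
By the {\it linear equation\/} we mean \eqref{3.7} without the term $W\cdot\nabla\omega$. We work in the class of functions satisfying
\begin{equation}\label{3.8}
\varPsi(x,y)=\varPsi(-x,-y)=-\varPsi(x+\pi/k,\pi-y).
\end{equation}
This class contains $\cos y$ and is preserved by each term of \eqref{3.7}.

\smallskip
{\it Step~1: a quadratic form}. Let $G(\omega)=(\omega+\varPsi,\omega)$, and let $G(\cdot,\cdot)$ be the corresponding bilinear form. On the eigenspace of $-\Delta$ with eigenvalue $\lambda$, the form has coefficient $1-\lambda^{-1}$. In the class \eqref{3.8}, this coefficient is negative only for $\cos kx$, is zero only for $\cos y$, and is at least $3/7$ otherwise. We write
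$$
\omega=\chi\cos y+\tilde\omega,\qquad\tilde\omega\perp\cos y .
$$
On the space of functions $\tilde\omega$, the form $G$ is non-degenerate and has exactly one negative direction.

Let $\phi$ be the periodic solution of \eqref{1.4} with $\kappa=k$, $z=\sigma$, and mean value $1$. By the uniqueness in Lemma~\ref{l1.3}, we have $\phi(y)=\phi(\pi-y)=\overline{\phi(-y)}$. Hence $e_+=\Delta\Real(e^{ikx}\phi)$ satisfies \eqref{3.8}, and $Me_+=\sigma e_+$. Translation by $\pi$ in $y$ gives a function $e_-$ in the same class with $Me_-=-\sigma e_-$.

Since $M$ is skew-symmetric for $G$, we have $G(e_\pm)=0$. A non-degenerate form with one negative direction cannot vanish on a plane. We can therefore rescale $e_-$ so that $G(e_+,e_-)=-1$. Set
$$
\alpha_\pm=-G(\omega,e_\mp),\qquad\alpha=(\alpha_+,\alpha_-),\qquad\tilde\omega=\alpha_+e_++\alpha_-e_-+\omega_c .
$$
The function $\omega_c$ is $G$-orthogonal to the negative vector $e_++e_-$, so that $G(\omega_c)\ge c\|\omega_c\|^2$. Moreover, $G(\omega)=G(\omega_c)-2\alpha_+\alpha_-$. It follows that
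\begin{equation}\label{3.9}
G(\omega)+(\alpha_++\alpha_-)^2=G(\omega_c)+|\alpha|^2\asymp\|\tilde\omega\|^2 .
\end{equation}
If $G(\omega)\le0$, then $\|\tilde\omega\|$ is also bounded by a multiple of the coefficient of $\cos kx$. The velocity of this mode is vertical, and therefore
\begin{equation}\label{3.10}
G(\omega)\le0\quad\Longrightarrow\quad|\alpha|^2\asymp\|\tilde\omega\|^2\le C\|W_2\|^2,\qquad|G(\omega)|\le(1-k^2)\|W_2\|^2 .
\end{equation}

The terms $M\omega$ and $W\cdot\nabla\omega$ are orthogonal to $\omega+\varPsi$, and $\lambda-1\ge1-\lambda^{-1}$ for $\lambda>0$. Thus solutions of both \eqref{3.7} and the linear equation satisfy
\begin{equation}\label{3.11}
\p_tG(\omega)\le-2G(\omega).
\end{equation}
Testing \eqref{3.7} against smooth functions, we also find that
\begin{equation}\label{3.12}
\dot\alpha_\pm=\pm\sigma s\,\alpha_\pm+O\bigl((1+\|\omega\|)\|\tilde\omega\|\bigr),\qquad\dot\chi=-\chi+O(\|\tilde\omega\|^2).
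\end{equation}
Here we used that $\cos y$ does not interact with itself and that its interaction with $\tilde\omega$ has zero mean value in $x$. For the linear equation, the two remainders are $O(\|\tilde\omega\|)$ and $0$.

\smallskip
{\it Step~2: the linear equation}. By \eqref{3.11} and \eqref{3.12}, the derivative of the quantity in \eqref{3.9} is at most $2\sigma s+C$ times that quantity. Hence the resolving operator $\varPhi(t,t')$ of the linear equation satisfies
\begin{equation}\label{3.13}
\|\varPhi(t,t')\|_{L^2\to L^2}\le C(s')^Ce^{\sigma(s'-s)},\qquad t'\le t\le0,\quad s'=e^{-t'}.
\end{equation}
For $t_*\le0$, put
$$
\II f(t)=\int_{-\infty}^t\varPhi(t,t')f(t')\,dt',\qquad\|f\|_{\mu,m}=\sup_{t\le t_*}e^{\mu s}\|f(t)\|_{H^m}.
$$
Then
\begin{equation}\label{3.14}
\|\II f\|_{\mu',m+1}\le C\|f\|_{\mu,m}\qquad\mbox{for $\mu>\sigma$, $0<\mu'<\mu$, $m\ge0$},
\end{equation}
where $C$ does not depend on $t_*$. Indeed, the $L^2$ bound follows from \eqref{3.13}. The Duhamel formula for the heat equation on $[t-1,t]$ then gains half a derivative at a time, and each step costs only a factor $Cs$.

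Consider next the solution of the linear equation that equals $e_+$ at $t=-n$. By \eqref{3.11}, it satisfies $G\le0$. In view of \eqref{3.10} and \eqref{3.12}, the function $J=\alpha_+^2-\alpha_-^2$ satisfies
$$
\dot J\ge(2\sigma s-C)|\alpha|^2 .
$$
Fix $t_0\le0$ such that $\sigma s\ge C$ for $t\le t_0$. Then $J$ is positive on $[-n,t_0]$, and we rescale the solution so that $J(t_0)=1$. Since $|\alpha|^2\ge J$, we obtain
$$
\int_{-n}^t\|\omega\|^2dt'\le CJ(t)\le Cs^Ce^{-2\sigma s},\qquad-n\le t\le t_0 .
$$
By parabolic regularity, a subsequence converges as $n\to\infty$ to a solution $\Omega$ of the linear equation. It has order $\sigma$ and contains only the frequencies $\pm k$ in $x$. Since $J(t_0)=1$, we have $\Omega(t)\ne0$ for $t\le t_0$.

\smallskip
{\it Step~3: proof of\/} (i). We solve the equation
\begin{equation}\label{3.15}
\omega=a\Omega-\II(W\cdot\nabla\omega).
\end{equation}
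Fix $m\ge1$, $\mu\in(\sigma/2,\sigma)$, and $\mu'\in(\mu,2\mu)$. By \eqref{3.14}, the bilinear term has norm at most $C\exp(-(\mu'-\mu)e^{-t_*})$ in the space with norm $\|\cdot\|_{\mu,m+1}$. If $a$ ranges over a disc in $\C$ and $t_*$ is sufficiently negative, then the contraction principle gives a solution that is holomorphic in $a$. By uniqueness, the solutions obtained for different discs and different $m$ agree near $t=-\infty$.

For real $a$, we continue $U+W$ to all times as a solution of the unforced 2D NS system with zero mean value. It is smooth in all variables and decays exponentially in every Sobolev norm as $t\to+\infty$. The same is true of its derivatives in $a$, which solve linear parabolic equations with exponentially decaying coefficients.

By \eqref{3.14} and \eqref{3.15}, the function $\omega$ has order $\sigma$. Let $\omega^1=a\Omega,\omega^2,\dots$ be the Picard iterates for \eqref{3.15}. They are polynomials in $a$ and $e^{\pm ikx}$. Induction based on \eqref{3.14} shows that $\omega-\omega^j$ has order $(j+1)\sigma$; the derivatives in $a$ are estimated by the Cauchy formula. Thus $\omega$ is a profile. Differentiation in space, the operator $\Delta^{-1}$, products, and multiplication by $s\sin y$ preserve profiles. Hence $\varPsi$, $\p_t\varPsi$, and
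$$
P=-\Delta^{-1}\diver\diver(U\otimes W+W\otimes U+W\otimes W)
$$
are profiles as well. They vanish for $a=0$.

\smallskip
{\it Step~4: positivity of $\rho$}. The function $R$ is smooth by (i), and $R(0)=0$. The second symmetry in \eqref{3.8} changes the sign of $(U_1+W_1)W_2$, so that $R_{12}=0$.

By \eqref{3.11}, the function $e^{2t}G(\omega)$ is non-increasing. It tends to zero at $-\infty$, and therefore $G(\omega)\le0$ for all $t$. The energy identity shows that $E=\langle|U+W|^2-|U|^2\rangle$ satisfies $\dot E=-2E-2G(\omega)$. Hence $\int E\,dt=-\int G\,dt$, and \eqref{3.10} gives
\begin{equation}\label{3.16}
\rho(a)=\int_\R\bigl(2\|W_2\|^2-E\bigr)dt\ge\int_\R\|W_2\|^2dt\ge c\int_\R\|\tilde\omega\|^2dt .
\end{equation}

\smallskip
{\it Step~5: unboundedness of $\rho$}. Suppose that $\rho$ is bounded. All constants in this step are independent of $a\in\R$. Relations \eqref{3.16}, \eqref{3.10}, and \eqref{3.12} imply that
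$$
\int_\R|\alpha|^2dt\le C,\qquad|\chi|\le C,\qquad|\dot\alpha|\le C(s+|\alpha|)|\alpha|\quad\mbox{for $t\le0$}.
$$
On the interval $[t-1/s,t]$, both the minimum of $|\alpha|$ and the variation of $\alpha$ are therefore at most $C\sqrt s$. Thus $|\alpha(t)|\le C\sqrt s$. Returning to \eqref{3.12}, we find $t_1\le t_0$, independent of $a$, such that
$$
\dot J\ge(2\sigma s-C\sqrt s)|\alpha|^2\ge\tfrac32\sigma s|\alpha|^2\quad\mbox{for $t\le t_1$}.
$$
Since $J(-\infty)=0$ and $J(t_1)\le C$, it follows that
$$
\int_{-\infty}^ts'\|\tilde\omega\|^2dt'\le CJ(t)\le Ce^{-3\sigma s/2}\quad\mbox{for $t\le t_1$}.
$$
Equation \eqref{3.7} gives $\p_t\|\omega\|^2+2\|\nabla\omega\|^2\le Cs\|\tilde\omega\|^2$, and we have $\|W\|_{L^\infty}\le C\|\nabla\omega\|$. Consequently,
$$
\int_{-\infty}^t\|W\cdot\nabla\omega\|\,dt'\le Ce^{-3\sigma s/2}\quad\mbox{for $t\le t_1$}.
$$
Using \eqref{3.13} and summing over unit intervals in $s'$, we see that $\II(W\cdot\nabla\omega)(t_1)$ is bounded in $L^2$ uniformly in $a$. So is $\omega(t_1)$. Equation \eqref{3.15}, which holds for all $t\le0$, now yields $|a|\,\|\Omega(t_1)\|\le C$ for every $a\in\R$. This is impossible, and Proposition~\ref{p3.1} is proved.

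\subsection{The linearised problem: proof of Proposition~\ref{p3.2}}
\label{s3.3}
The equation splits into Fourier modes in $x$, and negative frequencies are obtained by conjugation. For $\kappa=0$ it is the heat equation for $w_1$, and the Duhamel integral from $-\infty$ has the required properties. We thus fix a frequency $\kappa>0$ of the form \eqref{3.1}. It tends to $\kappa_0=jk\ge0$ as $N\to\infty$.

Until the end of the subsection, norms are the usual ones on $(0,2\pi N)$, and $\p_x$ is replaced by $i\kappa$. The phase space is $H_\kappa=\{\nabla^\bot\psi:\psi\in H_0^1\}$ with the $L^2$ norm. Dividing the equation by $s$ and taking $s$ as the independent variable, we obtain the operator
\begin{gather*}
\PP_\kappa w=-\p_sw-Mw+s^{-1}Lw+s^{-1}\Pi\bigl(i\kappa Yw+w_2\p_yY\,\ee\bigr),\\
Mw=-\Pi(i\kappa\sin y\,w+w_2\cos y\,\ee).
\end{gather*}
The operator $M$ is bounded in $H_\kappa$ uniformly in $N$, and it acts on $\curl w$ by formula \eqref{1.3}. The following estimate for the inviscid problem is proved in the Appendix.

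\begin{lemma}\label{l3.5}
Given $\kappa_0$, $\beta'$, and $\beta$, there are $\gamma_0\in(\beta',\beta)$ and $C>0$ with the following property. Let $N$ and $s_0$ be sufficiently large, and let $\kappa>0$ be sufficiently close to $\kappa_0$, the three thresholds depending only on $\kappa_0,\beta',\beta$. Then there are a Lipschitz function $\Gamma$ on $[s_0,\infty)$, with $\Gamma(s_0)=0$ and $\gamma_0\le\Gamma'\le\beta$, and a linear mapping $g\mapsto w$ such that, if $g:[s_0,\infty)\to H_\kappa\cap H^2$ is continuous and $\|g(s)\|_{H^2}\le e^{-\Gamma(s)}$, then $w$ is continuous in $H^2$, continuously differentiable in $H^1$, and satisfies
\begin{gather}
-\p_sw=Mw+g,\label{3.17}\\
\|w(s)\|_{H^2}\le Cs^{7/12}e^{-\Gamma(s)},\label{3.18}\\
|w_1(s,y)|+|\p_sw_1(s,y)|\le Cs^{5/12}e^{-\Gamma(s)}\quad\mbox{for $y=0,\,2\pi N$}.\label{3.19}
\end{gather}
\end{lemma}

Let $\XX$ be the space of continuous functions $f:[s_0,\infty)\to H_\kappa$ with finite norm $\sup e^{\Gamma(s)}\|f(s)\|$. We construct an approximate right inverse of $\PP_\kappa$ on $\XX$. In Steps~1--3 we assume that $\|f\|_\XX\le1$, and the constants do not depend on $s_0$.

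\smallskip
{\it Step~1: reduction to a smooth right-hand side}. Let $K$ be the orthogonal projection in $H_\kappa$ that retains the frequencies $l\le l_*$ in the sine series of $\psi$, where $l_*=4(\kappa_0+1)/\beta'$. Then
$$
\|Kw\|_{H^2}\le C\|w\|,\qquad\|w_2\|\le\|Kw\|+\tfrac{\beta'}4\|w\| .
$$
It follows that
$$
\Real(Mw,w)\le\|w\|\,\|w_2\|\le\tfrac{\beta'}2\|w\|^2+\tfrac1{\beta'}\|Kw\|^2 .
$$
Solutions of the no-slip problem
$$
-\p_sw^a-Mw^a+s^{-1}Lw^a+\tfrac1{\beta'}Kw^a=f
$$
therefore satisfy $-\p_s\|w^a\|\le\frac{\beta'}2\|w^a\|+\|f\|$. We solve this problem for $s\le n$ with zero data at $s=n$, and let $n\to\infty$. Since $\Gamma'>\beta'$, we obtain a solution with $\|w^a(s)\|\le Ce^{-\Gamma(s)}$. Let $w^b=\nabla^\bot\psi$ be the solution of \eqref{3.17} given by Lemma~\ref{l3.5} for $g=Kw^a/\beta'$.

\smallskip
{\it Step~2: the boundary layer}. The field $w^b$ slips along the walls. We correct it near $y=0$; the other wall is treated in the same way. Let $\vartheta(t)$ be the value of $\p_y\psi$ at $y=0$, regarded as a function of $t=-\log s$, and let
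$$
\zeta(t,y)=\int_0^\infty\vartheta(t-\tau)\,\frac{e^{-y^2/4\tau}}{\sqrt{\pi\tau}}\,d\tau .
$$
Then $\p_t\zeta=\p_y^2\zeta$ for $y>0$, and $\p_y\zeta(t,0)=-\vartheta(t)$.

Put $m(s)=s^{5/12}e^{-\Gamma(s)}$ and $p=\gamma_0s/2$. Since $\Gamma(se^\tau)-\Gamma(s)\ge\gamma_0s\tau$, inequality \eqref{3.19} shows that, for $s_0\ge4/\gamma_0$,
$$
|\vartheta(t-\tau)|+s^{-1}|\dot\vartheta(t-\tau)|\le Cm(s)e^{-p\tau}.
$$
The Laplace transform in $\tau$ of the kernel is $p^{-1/2}e^{-\sqrt p\,y}$, and the $y$-derivative of the kernel has constant sign. Hence
\begin{equation}\label{3.20}
s^{1/2}|\zeta|+|\p_y\zeta|+s^{-1/2}|\p_t\zeta|+s^{-1}|\p_t\p_y\zeta|\le Cm(s)e^{-c\sqrt s\,y}.
\end{equation}
Choose a smooth function $\chi$ equal to $1$ for $y\le1/2$ and to $0$ for $y\ge1$, and set
$$
\varphi(t,y)=\chi(y)\bigl(\zeta(t,y)-\zeta(t,0)\bigr).
$$
Then $\psi+\varphi$ and its $y$-derivative vanish at $y=0$. We have
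$$
(\p_t-\p_y^2)\varphi=-\chi\,\p_t\zeta(t,0)-2\chi'\p_y\zeta-\chi''\bigl(\zeta-\zeta(t,0)\bigr).
$$
Using \eqref{3.20} and the inequality $|\sin y|\le y$, we obtain $\|\nabla^\bot\varphi\|\le Cm(s)$ and
\begin{equation}\label{3.21}
s^{-1}\|(\p_t-\p_y^2)\varphi\|_{H^1}+\|\sin y\,\p_y\varphi\|+\|\varphi\|\le Cs^{-1/2}m(s).
\end{equation}
Let $w^c$ be the sum of $\nabla^\bot\varphi$ and the analogous field at the other wall, where $\sin y$ also vanishes. Since $-\p_s=s^{-1}\p_t$, inequality \eqref{3.21} gives\begin{equation}\label{3.22}
\|{-\p_sw^c}-Mw^c-s^{-1}\Pi\Delta w^c\|\le Cs^{-1/12}e^{-\Gamma(s)}.
\end{equation}

\smallskip
{\it Step~3: an exact right inverse}. The function $\GG f=w^a+w^b+w^c$ satisfies the no-slip condition, is linear in $f$, and does not depend on $Y$. Moreover,
$$
\|\GG f(s)\|\le Cs^{7/12}e^{-\Gamma(s)}.
$$
We have $\PP_\kappa\GG f=f+\RR f$, where $\RR f$ is the sum of three terms:
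\begin{itemize}
\item the term $-s^{-1}\Pi\Delta w^b$, whose norm is at most $Cs^{-5/12}e^{-\Gamma}$ by \eqref{3.18};
\item the expression estimated in \eqref{3.22};
\item the term containing $Y$, whose norm is at most $Cs^{-5/6}\|\GG f\|\le Cs^{-1/4}e^{-\Gamma}$.
\end{itemize}
Thus $\|\RR\|_{\XX\to\XX}\le Cs_0^{-1/12}$. We fix $s_0$, independent of $N$, for which this number is at most $1/2$. Then $\GG(I+\RR)^{-1}$ is a right inverse of $\PP_\kappa$. It depends continuously on $Y$, because $\RR$ does.

\smallskip
{\it Step~4: conclusion}. Let $f$ now be a Fourier coefficient of the function in Proposition~\ref{p3.2}, normalised so that $\|f\|\le e^{-\beta s}$. Since $\Gamma'\le\beta$, the function $s^{-1}\Pi f$ lies in the unit ball of $\XX$. Step~3 gives a solution of $\PP w=\Pi f$ with $\|w\|\le Cse^{-\gamma_0s}$ for $s\ge s_0$. We continue it up to $t=0$ by solving the Cauchy problem on an interval of fixed length, which preserves this bound.

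The right-hand side of the Stokes equation $\p_tw+Lw=\Pi(f-Q(b,w))$ has norm at most $Cs^2e^{-\gamma_0s}$. The smoothing estimate on $[t-1,t]$ therefore gives
$$
\|L^{1/2}w(t)\|\le Cs^2e^{-\gamma_0s}.
$$
Its constant is independent of $N$, because it uses only the fact that $L$ is self-adjoint and non-negative. Since $\|L^{1/2}w\|=\|\nabla w\|$ and $\gamma_0>\beta'$, summation over the frequencies \eqref{3.1} yields \eqref{3.4}. Applying the last two arguments to the difference of two solutions, we obtain the continuity in $(Y,f)$. Proposition~\ref{p3.2} is proved.

\subsection{Transfer principle: proof of Proposition~\ref{p3.3}}
\label{s3.4}
We omit the index $\xi$. All estimates below are uniform in $\xi\in\KK$. The substitution
\begin{equation}\label{3.23}
u(t,x,y)=Nv(N^2t,Nx,Ny)
\end{equation}
transforms \eqref{1}, \eqref{2} into the no-slip NS system in $D_N$ with the force $N^{-3}h(y/N)\ee$. That system has the exact solution
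$$
b=U+Y\ee,\qquad Y(t,y)=N^{-1}Z(t/N^2,y/N).
$$
Since $\|Y(t)\|_{C^1}\le CN^{-1}s^{C/N^2}$ for $t\le0$, condition \eqref{3.3} holds for large $N$.

\smallskip
{\it Step~1: modulation}. For a function $f(t,x,y,a)$, we write
$$
[f](t,x,y)=f\bigl(t,x,y,A(x/N,y/N)\bigr).
$$
This is a function on $D_N$, because $kN\ell\in2\pi\Z$. Put $\bar w=\nabla^\bot[\varPsi]$. This field is divergence-free and vanishes near the walls. The error with which $b+\bar w$ solves the NS system is
$$
\bar r=\p_t\bar w-\Delta\bar w+Q(b,\bar w)+(\bar w\cdot\nabla)\bar w+\nabla[P].
$$
Let us expand it by the rule $\nabla[f]=[\nabla f]+N^{-1}[\p_af]\,(\nabla A)(\cdot/N)$. The terms that contain no factor $N^{-1}$ cancel by Proposition~\ref{p3.1}(i). Thus $N\bar r$ is a finite sum of functions $[f]$, where $f$ is a profile, multiplied by non-negative powers of $N^{-1}$, by rescaled derivatives of $A$, and possibly by $NY$ or $N\p_yY$. In particular,
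\begin{equation}\label{3.24}
\|\bar w(t)\|_{C^1}+N|\bar r(t)|_0\le Ce^{-ct}\quad\mbox{for $t\ge0$}.
\end{equation}

Let $\gamma=\min(\sigma/3,1)$. If $f$ is a polynomial in $a$ and $e^{\pm ikx}$, then $[f]$ has a degree independent of $N$, by \eqref{3.5}. The definition of a profile therefore gives real decompositions $\bar w=w'+w''$ and $\bar r=r'+r''$ for $t\le0$ such that $w'$ and $r'$ have a fixed degree, and
\begin{equation}\label{3.25}
\|w'\|_{C^1}+N|r'|_0\le Ce^{-2\gamma s},\qquad\|w''\|_{C^1}+N|r''|_0\le Ce^{-3s}.
\end{equation}
These four functions depend continuously on $\xi$ in the weighted norms of \eqref{3.25}.

\smallskip
{\it Step~2: improving the decay of the error}. We construct no-slip fields $w^j$ and functions $g^j$ on $(-\infty,0]$, of degrees independent of $N$, such that
\begin{gather}
\PP w^j+\Pi\bigl(r'+Q(w',w^j)+(w^j\cdot\nabla)w^j\bigr)=\Pi g^j,\label{3.26}\\
|w^j|_1\le C_jN^{-1}e^{-3\gamma s/2},\qquad|g^j|_0\le C_jN^{-1}e^{-(j+2)\gamma s}.\label{3.27}
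\end{gather}
We begin with $w^0=0$ and $g^0=r'$. Given $w^j$ and $g^j$, Proposition~\ref{p3.2} provides a solution of $\PP\eta=-\Pi g^j$ with
$$
|\eta|_1\le CN^{-1}e^{-(j+3/2)\gamma s}.
$$
We set
$$
w^{j+1}=w^j+\eta,\qquad g^{j+1}=Q(w'+w^j,\eta)+(\eta\cdot\nabla)\eta .
$$
Then \eqref{3.26} holds for $j+1$, and \eqref{3.27} follows from \eqref{3.2} and \eqref{3.25}.

We stop at an index $j$ for which $(j+2)\gamma\ge3$. For $t\le0$, the field $\tilde v=b+\bar w+w^j$ solves the NS system with the error $r=g^j+r''+Q(w'',w^j)$, and
\begin{equation}\label{3.28}
|r(t)|_0\le CN^{-1}e^{-3s}.
\end{equation}
For each $t$, the field $\tilde v(t)$ depends continuously on $\xi$.

\smallskip
{\it Step~3: an exact solution}. Let $v^n$ be the solution of the NS system that equals $\tilde v$ at $t=-n$, and let $d^n=v^n-\tilde v$. In the energy estimate for $d^n$, we use the bounds
$$
\|\nabla b\|_{L^\infty}\le2s,\qquad\|\nabla\bar w\|_{L^\infty}+\|w^j\|_{L^\infty}\le Ce^{-\gamma s},
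$$
and integrate by parts in the term containing $\nabla w^j$. This gives
$$
\p_t|d^n|_0^2+|\nabla d^n|_0^2\le(4s+Ce^{-\gamma s})|d^n|_0^2+2|r|_0|d^n|_0 .
$$
Note that $\int_{t'}^te^{-\tau}d\tau=s'-s$. By \eqref{3.28} and the Gronwall inequality,
\begin{equation}\label{3.29}
|d^n(t)|_0\le CN^{-1}e^{-3s}\quad\mbox{for $-n\le t\le0$},\qquad\int_{-n}^0|\nabla d^n|_0^2\,dt\le C .
\end{equation}
For $n'>n$, the same computation and the Ladyzhenskaya inequality give
$$
\p_t|v^{n'}-v^n|_0^2\le\bigl(4s+Ce^{-\gamma s}+C_N|\nabla d^n|_0^2\bigr)|v^{n'}-v^n|_0^2 .
$$
At $t=-n$ this difference equals $d^{n'}(-n)$. Hence
$$
|v^{n'}(t)-v^n(t)|_0\le C_N\exp(2e^n-3e^n)\quad\mbox{for $-n\le t\le0$}.
$$
Thus $v^n$ converges, uniformly in $\xi$, to a solution $v$ on $(-\infty,0]$. We continue it to all times. For each $t$, it depends continuously on $\xi$, and $|v(t)-b(t)|_0\to0$ as $t\to-\infty$. The corresponding functions \eqref{3.23}, which we denote by $u^N$, therefore form a continuous family in $\EE$.

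For $t\ge0$, we compare $v$ directly with $b+\bar w$. We have $\|\nabla(b+\bar w)\|_{L^\infty}\le Ce^{-ct}+CN^{-2}$, and the difference at $t=0$ is $O(N^{-1})$. By \eqref{3.24} and the energy estimate, $|v-b-\bar w|_0\le CN^{-1}$ for $0\le t\le N$. Combining this with \eqref{3.27} and \eqref{3.29}, we obtain
\begin{equation}\label{3.30}
|v(t)-b(t)-[W](t)|_0\le CN^{-1}e^{-\gamma s}\quad\mbox{for $-\infty<t\le N$}.
\end{equation}
In particular, $|v(N)|_0\le CN^{-1}$. This means that $u^N(1/N)$ is bounded in $H$.

\smallskip
{\it Step~4: the weak limit}. Let $\varphi\in C_0^\infty(D,\R^2)$ be divergence-free. We test the difference of the equations for $v$ and $b$ against $N\varphi(\cdot/N)$ and integrate in time:
\begin{multline}\label{3.31}
N\bigl\langle(v-b)(N)\cdot\varphi(\cdot/N)\bigr\rangle_N
=N^{-1}\int_{-\infty}^N\bigl\langle(v-b)\cdot(\Delta\varphi)(\cdot/N)\bigr\rangle_Ndt\\
+\int_{-\infty}^N\bigl\langle(v\otimes v-b\otimes b):(\nabla\varphi)(\cdot/N)\bigr\rangle_Ndt .
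\end{multline}
By \eqref{3.30}, the first term on the right is $O(N^{-1})$.

Put $d=v-b-[W]$. The tensor $v\otimes v-b\otimes b$ differs from $[(U+W)\otimes(U+W)-U\otimes U]$ by products of the types
$$
Ud,\qquad[W]d,\qquad Y[W],\qquad Yd,\qquad dd .
$$
The integral over $(-\infty,N]$ of the mean modulus of each of them is $O(N^{-1})$. For the last two we use that they are $O(N^{-2})$ on $[0,N]$.

We return to the variables of $D$ and average over the periodic variables $(Nx,Ny)\in\T$. The right-hand side of \eqref{3.31}, multiplied by the area of $D$, then converges to
$$
\int_DR(A):\nabla\varphi=-\int_D\rho(A)\,\p_x\varphi_1=(\Theta(A),\varphi).
$$
Here we used that $R$ is diagonal and that $\p_y\varphi_2=-\p_x\varphi_1$. In the original variables, $b(N)$ is the field $(Ne^{-N}\sin Ny+Z(1/N))\ee$, which tends to $Z(0)\ee$. Thus
$$
(u^N(1/N),\varphi)\to\bigl(Z(0)\ee+\Theta(A),\varphi\bigr)\quad\mbox{uniformly in $\xi$}.
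$$
The mappings $\xi\mapsto u^N(1/N)$ are attainable, and Lemma~\ref{l1.2} completes the proof of Proposition~\ref{p3.3}.

\subsection{Convexification principle: proof of Proposition~\ref{p3.4}}
\label{s3.5}
{\it Step~1: proof of\/} (i). The space $H$ is the orthogonal sum of the fields $f(y)\ee$ and the subspace $H_0$ of fields with zero mean value in $x$. The fields $Z(0)\ee$ are dense in the first summand, and $\Theta(\aA)\subset H_0$. By the Hahn--Banach theorem, it suffices to show that a field $\varphi\in H_0$ must vanish if
$$
\sup_{A\in\aA}\int_D\p_x\rho(A)\,\varphi_1\le C .
$$

Let $I\subset(0,2\pi)$ be an interval and let $g(x)=\int_I\varphi_1(x,y)\,dy$. Take $A=a(x)\chi(y)$, where $a$ is a trigonometric polynomial, and let $\chi$ tend boundedly to the indicator function of $I$. We obtain $\int\p_x\rho(a)\,g\,dx\le C$. This inequality extends to all smooth periodic functions $a$. Averaging over their translates, we get
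$$
-\int\rho(a)\,g_\e'\,dx\le C
$$
for any mollification $g_\e$ of $g$.

Suppose that $g_\e'<0$ on some interval. Take $a=a_*\vartheta$, where $a_*\in\R$ and $\vartheta$ is supported in that interval and equals $1$ on a smaller one. Since $\rho\ge0$ and $\rho(0)=0$, we get $c\rho(a_*)\le C$ for every $a_*$. This contradicts Proposition~\ref{p3.1}(ii). Thus the periodic function $g_\e$ is non-decreasing, and hence constant. Its mean value is zero, so that $g=0$. As $I$ is arbitrary, $\varphi_1=0$. The divergence and tangency conditions now give $\varphi=0$.

\smallskip
{\it Step~2: proof of\/} (ii). We use the relaxation argument of~\cite{AS,Shi}, with $y$ in the place of time. Let $\vartheta:\R\to[0,1]$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\Lambda_i=\lambda_1+\dots+\lambda_i$ and $\Lambda_0=0$, and define smooth $1$-periodic functions by
$$
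\chi_{i,n}(\tau,\xi)=\vartheta\bigl(n(\tau-\Lambda_{i-1}(\xi))\bigr)\,\vartheta\bigl(n(\Lambda_i(\xi)-\tau)\bigr),\qquad0\le\tau\le1 .
$$
At each point, at most one of them is non-zero. On $[0,1]$, the function $\chi_{i,n}$ differs from the indicator function of an interval of length $\lambda_i(\xi)$ on a set of measure at most $2/n$. For each $n$, the family
$$
Z_\xi=\sum_i\lambda_i(\xi)Z^i,\qquad A_{\xi,n}(x,y)=\sum_i\chi_{i,n}(ny,\xi)A^i(x,y)
$$
is continuous. Since $\rho(0)=0$, we have
$$
\p_x\rho(A_{\xi,n})=\sum_i\p_x\rho\bigl(\chi_{i,n}(ny,\xi)A^i\bigr).
$$
No derivative in $y$ occurs here, so these functions are uniformly bounded. As $n\to\infty$, they converge weakly in $L^2(D)$ to $\sum_i\lambda_i(\xi)\p_x\rho(A^i)$, uniformly in $\xi$. Assertion (ii) now follows from Proposition~\ref{p3.3} and Lemma~\ref{l1.2}.

\section{Appendix: proof of Lemma~\ref{l3.5}}
\label{s4}
In this section, constants do not depend on $N$, $s_0$, or $\kappa$, and $s'$ is an integration variable.

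\smallskip
{\it Step~1: regularity}. Suppose that a solution of \eqref{3.17} satisfies $\|w(s)\|\le Cs^pe^{-\Gamma(s)}$ for some $p\ge0$. Its vorticity $\omega$ solves
$$
-\p_s\omega+i\kappa\sin y\,\omega=\curl g-w_2\sin y
$$
and decays exponentially in $H^{-1}$ as $s\to\infty$. Hence
$$
\omega(s)=\int_s^\infty e^{-i\kappa(s'-s)\sin y}\,(\curl g-w_2\sin y)(s')\,ds' .
$$
We have $\|w_2\|_{H^1}\le C\|w\|$, because $\p_yw_2=-i\kappa w_1$. Multiplication by the exponential has norm at most $C(1+s'-s)$ in $H^1$. Since $\Gamma'\ge\gamma_0$, it follows that $\|\omega(s)\|_{H^1}\le Cs^pe^{-\Gamma(s)}$. Using the equation once more, we obtain
\begin{equation}\label{4.1}
\|w(s)\|_{H^2}+\|\p_sw(s)\|_{H^1}\le Cs^pe^{-\Gamma(s)},
\end{equation}
together with the continuity properties stated in the lemma.

\smallskip
{\it Step~2: the case $\kappa_0=0$}. Let $\kappa\le\beta'/4$ and $\Real z\ge\beta'$. We use the substitution familiar from Howard's semicircle theorem: $w=\nabla^\bot(\mu\eta)$, where $\mu=z+i\kappa\sin y$. The equation $(z-M)w=f$ becomes
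$$
(\mu^2\eta')'-\kappa^2\mu^2\eta=\curl f,\qquad\eta\in H_0^1 .
$$
Since $|\mu/z-1|\le1/4$, we have $\Real(\mu^2/z^2)\ge7/16$. The Lax--Milgram lemma gives a unique solution, which satisfies $\|\eta'\|+\kappa\|\eta\|\le C|z|^{-2}\|f\|$. Thus $\|(z-M)^{-1}\|\le C/|z|$ in $H_\kappa$.

As $M$ is uniformly bounded, the Cauchy formula yields $\|e^{\tau M}\|\le Ce^{\beta'\tau}$ for $\tau\ge0$. Take any $\gamma_0\in(\beta',\beta)$ and set
$$
\Gamma(s)=\gamma_0(s-s_0),\qquad w(s)=\int_s^\infty e^{(s'-s)M}g(s')\,ds' .
$$
Then \eqref{4.1} holds with $p=0$, which implies \eqref{3.18} and \eqref{3.19}.

\smallskip
{\it Step~3: the resolvent for $\kappa_0\ge k$}. From now on, $M$ acts on vorticities $\omega\in L^2(0,2\pi N)$ by formula \eqref{1.3}, with $\psi\in H_0^1$. It is uniformly bounded, and so are the mappings $\omega\mapsto w\in H^1$ and
$$
T\omega=\bigl(\psi'(0),\psi'(2\pi N)\bigr)\in\C^2 .
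$$
For $\Real z\ge\beta'$, the equation $(z-M)\omega=f$ is equivalent to
\begin{equation}\label{4.2}
\psi''-q\psi=\frac f{z+i\kappa\sin y},\qquad\omega=\frac{f-i\kappa\sin y\,\psi}{z+i\kappa\sin y}.
\end{equation}
By Lemma~\ref{l1.3}(i) and \eqref{1.5}, the Dirichlet problem for \eqref{4.2} on each cell $[2\pi j,2\pi(j+1)]$ is uniquely solvable, with uniform bounds. We can thus write $\psi=\psi_f+\psi_\xi$. Here $\psi_f$ solves \eqref{4.2} on each cell and vanishes at all nodes $2\pi j$, while $\psi_\xi$ solves \eqref{1.4} on each cell and takes values $\xi_j$ at the nodes, with $\xi_0=\xi_N=0$.

Since the Wronskian of $\phi_1$ and $\phi_2$ equals $1$, the one-sided derivatives at a node are
\begin{equation}\label{4.3}
\psi_\xi'(2\pi j+0)=\frac{\xi_{j+1}-\phi_1(2\pi)\xi_j}{\phi_2(2\pi)},\qquad
\psi_\xi'(2\pi j-0)=\frac{\phi_2'(2\pi)\xi_j-\xi_{j-1}}{\phi_2(2\pi)}.
\end{equation}
The continuity of $\psi'$ is therefore equivalent to the system
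$$
\xi_{j+1}+\xi_{j-1}-2\DD(z)\xi_j=(F(z)f)_j,\qquad1\le j\le N-1,
$$
where $(F(z)f)_j$ is the jump of $-\phi_2(2\pi)\psi_f'$ at $2\pi j$. This system is diagonal in the orthonormal basis of $\C^{N-1}$ formed by the vectors
\begin{equation}\label{4.4}
\bigl(\sqrt{2/N}\,\sin j\theta_m\bigr)_{j=1}^{N-1},\qquad\theta_m=\pi m/N,\quad1\le m\le N-1 .
\end{equation}
Denoting by $\pi_m$ the corresponding orthogonal projections, we obtain
\begin{equation}\label{4.5}
(z-M)^{-1}=R_0(z)+\sum_{m=1}^{N-1}\frac{E(z)\pi_mF(z)}{2(\cos\theta_m-\DD(z))}.
\end{equation}
Here $R_0(z)f$ is given by the second formula in \eqref{4.2} with $\psi=\psi_f$, and $E(z)\xi$ is given by the same formula with $f=0$ and $\psi=\psi_\xi$. The operators $R_0$, $E$, and $F$ act cell by cell. They are therefore holomorphic and bounded in the half-plane $\Real z\ge\beta'$, uniformly in $N$.

\smallskip
{\it Step~4: eigenvalues near a vertical line}. Choose $\gamma_0\in(\beta',\beta)$ such that $\DD(\gamma_0;\kappa_0)\ne\pm1$. We claim that there are a number $\delta\in(0,\beta-\gamma_0)$, independent of $N$ and $\kappa$, and a set of at most $N$ real eigenvalues $\{\sigma_m,m\in\MM\}$, with spectral projections $P_m$, such that the following properties hold.
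\begin{itemize}
\item[\bf(a)] We have $MP_m=\sigma_mP_m$, and $|\sigma_m-\sigma_{m'}|\ge c|m-m'|/N$.
\item[\bf(b)] For any complex numbers $c_m$,
$$
\Bigl\|\sum_mc_mP_m\Bigr\|\le C\max_m|c_m|,\qquad
\Bigl\|T\sum_mc_mP_m\Bigr\|\le C\Bigl(\frac1N\sum_m|c_m|^2\Bigr)^{1/2}.
$$
\item[\bf(c)] If $P_\MM=\sum_mP_m$, then $(z-M)^{-1}(I-P_\MM)$ is holomorphic and uniformly bounded in the strip $|\Real z-\gamma_0|\le\delta$.
\end{itemize}
By Lemma~\ref{l1.3}(ii), the only point of the line $\Real z=\gamma_0$ at which $\DD(z;\kappa_0)$ can belong to $[-1,1]$ is $z=\gamma_0$. If $\DD(\gamma_0;\kappa_0)\notin[-1,1]$, then \eqref{1.5} and \eqref{4.5} prove the claim with $\MM=\varnothing$.

Suppose now that $\DD(\gamma_0;\kappa_0)=\cos\theta_*$ with $\theta_*\in(0,\pi)$. This root is simple. Hence there are $r\in(0,\gamma_0-\beta')$ and $\eta>0$ with the following properties for $\kappa$ close to $\kappa_0$ and $|\theta-\theta_*|\le\eta$. The equation $\DD(z)=\cos\theta$ has exactly one root in the disc $|z-\gamma_0|\le r$. This root is real, lies within $r/2$ of $\gamma_0$, and is a monotone function of $\theta$ whose derivative is bounded away from zero. Moreover, $|\DD'|\ge c$ on the disc, and $|\DD-\cos\theta|\ge c$ on its boundary.

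Put $\MM=\{m:|\theta_m-\theta_*|\le\eta\}$, and let $\sigma_m$ be the root for $\theta=\theta_m$. By \eqref{4.5}, the resolvent has at most a simple pole at $\sigma_m$, with residue
$$
P_m=-\frac{E(\sigma_m)\pi_mF(\sigma_m)}{2\DD'(\sigma_m)}.
$$
This proves (a).

Let us expand $E$ and $F$ in Taylor series at $\gamma_0$. Their $n$-th coefficients have norms at most $Cr^{-n}$. Since $|\sigma_m-\gamma_0|\le r/2$ and the projections $\pi_m$ are mutually orthogonal, termwise estimation gives the first inequality in (b), as well as
\begin{equation}\label{4.6}
\sum_m|\pi_mF(\sigma_m)f|^2\le C\|f\|^2 .
\end{equation}
If $z=\sigma_m$ and $\xi$ lies in the range of $\pi_m$, then $\psi_\xi'$ has no jumps, so that $\psi_\xi$ is the stream function of $E(\sigma_m)\xi$. By \eqref{4.3} and \eqref{4.4},
$$
|TE(\sigma_m)\xi|\le C(|\xi_1|+|\xi_{N-1}|)\le CN^{-1/2}|\xi| .
$$
Together with \eqref{4.6} and the Cauchy--Schwarz inequality, this proves the second inequality in (b).

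We turn to (c). By compactness and \eqref{1.5}, there is $\delta<r$ such that, in the strip, $|\DD(z)-\cos\theta_m|\ge c$ unless both $m\in\MM$ and $|z-\gamma_0|<r$. Thus the terms of \eqref{4.5} with $m\notin\MM$ have a uniformly bounded sum there. What remains of $(z-M)^{-1}(I-P_\MM)-R_0(z)$ is
$$
\sum_{m\in\MM}\Bigl(\frac{E(z)\pi_mF(z)}{2(\cos\theta_m-\DD(z))}-\frac{P_m}{z-\sigma_m}\Bigr).
$$
By (b), this function is uniformly bounded on the circle $|z-\gamma_0|=r$ and on the part of the strip outside the disc. It is holomorphic in the disc, and the maximum principle completes the proof of (c).

\smallskip
{\it Step~5: the weight}. By (a), for large $N$ there is $\gamma_*\in[\gamma_0,\gamma_0+\delta/4]$ whose distance from all the $\sigma_m$ is at least $c/N$. We assume that $s_0^{-1/6}\le\delta/4$ and set
$$
\gamma(s)=\begin{cases}\gamma_*+s^{-1/6}&\mbox{for $s\le N^3$},\\ \gamma_*&\mbox{for $s>N^3$},\end{cases}
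\qquad\Gamma(s)=\int_{s_0}^s\gamma(s')\,ds' .
$$
The function $\gamma$ is non-increasing and takes values in $[\gamma_0,\gamma_0+\delta/2]$. We have to solve the equation $-\p_s\omega=M\omega+f$, where $f=\curl g$ satisfies $\|f(s)\|\le Ce^{-\Gamma(s)}$.

By (c), we can write $I-P_\MM=P_-+P_+$, where the spectral projections $P_-$ and $P_+$ correspond to the remaining spectrum to the left and to the right of the strip. Integration over contours of bounded length gives
$$
\|e^{\tau M}P_-\|\le Ce^{(\gamma_0-\delta)\tau},\qquad\|e^{-\tau M}P_+\|\le Ce^{-(\gamma_0+\delta)\tau},\qquad\tau\ge0 .
$$
Hence the function
$$
\omega^{\rm reg}(s)=\int_s^\infty e^{(s'-s)M}P_-f(s')\,ds'-\int_{s_0}^se^{(s'-s)M}P_+f(s')\,ds'
$$
solves the equation with the right-hand side $(I-P_\MM)f$, and
\begin{equation}\label{4.7}
\|\omega^{\rm reg}(s)\|+\|\p_s\omega^{\rm reg}(s)\|\le Ce^{-\Gamma(s)}.
\end{equation}

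For $P_\MM f$, we choose the direction of integration according to the current value of $\gamma$. Define
$$
k_m(s,s')=\begin{cases}e^{\sigma_m(s'-s)}&\mbox{if $s'>s$ and $\sigma_m\le\gamma(s')$},\\
-e^{\sigma_m(s'-s)}&\mbox{if $s'<s$ and $\sigma_m>\gamma(s')$},\\0&\mbox{otherwise},\end{cases}
$$
and set
$$
\omega^\MM(s)=\int_{s_0}^\infty\sum_{m\in\MM}k_m(s,s')P_mf(s')\,ds' .
$$
The integral converges by the estimates of the next step, and differentiation shows that $-\p_s\omega^\MM=M\omega^\MM+P_\MM f$.

\smallskip
{\it Step~6: estimates of the kernel}. By definition,
\begin{equation}\label{4.8}
e^{\Gamma(s)-\Gamma(s')}|k_m(s,s')|\le\exp\bigl(-|\sigma_m-\gamma(s')|\,|s-s'|-B(s,s')\bigr),
\end{equation}
where
$$
B(s,s')=\int_{s'}^s\bigl(\gamma(s')-\gamma(\tau)\bigr)d\tau\ge0 .
$$

If $s'>N^3$, then $|\sigma_m-\gamma(s')|\ge c/N\ge c(s')^{-1/3}$. The right-hand side of \eqref{4.8} is then at most
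$$
K_1(s,s')=\exp\bigl(-c|s-s'|(s')^{-1/3}\bigr).
$$

If $s'\le N^3$, then $|\gamma(s')-\gamma(\tau)|\ge|(s')^{-1/6}-\tau^{-1/6}|$ for all $\tau$, and therefore
$$
e^{-B(s,s')}\le K_2(s,s')=\exp\Bigl(-\frac{|s-s'|^2}{12\max(s,s')^{7/6}}\Bigr).
$$
In this case, the separation property (a) also gives
$$
\frac1N\sum_me^{-2|\sigma_m-\gamma(s')|\,|s-s'|}\le C\Bigl(\frac1{|s-s'|}+\frac1N\Bigr)\le C\Bigl(\frac1{|s-s'|}+(s')^{-1/3}\Bigr).
$$

For $s'\in[s/2,2s]$, the kernels $K_1$ and $K_2$ decay in $|s-s'|$ on the scales $s^{1/3}$ and $s^{7/12}$, respectively. Outside this interval, both are at most $\exp(-c\max(s,s')^{2/3})$. Applying the two inequalities in (b), we obtain
\begin{align*}
e^{\Gamma(s)}\|\omega^\MM(s)\|&\le C\int_{s_0}^\infty(K_1+K_2)\,ds'\le Cs^{7/12},\\
e^{\Gamma(s)}|T\omega^\MM(s)|&\le C\int_{s_0}^\infty\Bigl(K_1+\bigl(|s-s'|^{-1/2}+(s')^{-1/6}\bigr)K_2\Bigr)ds'\\
&\le C\bigl(s^{1/3}+s^{7/24}+s^{5/12}\bigr).
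\end{align*}
The second bound also holds for $T\p_s\omega^\MM=-TM\omega^\MM-TP_\MM f$, because $M$ multiplies $k_m$ by the bounded factor $\sigma_m$.

Let $w$ be the velocity field with vorticity $\omega^{\rm reg}+\omega^\MM$. The last estimates and \eqref{4.7} imply \eqref{3.19} and the inequality $\|w(s)\|\le Cs^{7/12}e^{-\Gamma(s)}$. Step~1 now gives \eqref{3.18}, and Lemma~\ref{l3.5} is proved.

\end{document}
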